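\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sT}{{\mathcal T}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\Diff}{{\rm Diff}}
\newcommand{\hq}{/\!/}

\begin{document}

\title{The Real Analytic Mather--Thurston Map of the Circle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{section}{-1}

\section{Introduction}

In \cite{T}, extending work of Mather \cite{Ma}, Thurston expressed the homology of groups of $C^\infty$ diffeomorphisms through Haefliger's classifying space. For the circle his theorem reads as follows. A foliation of $B\times S^1$ transverse to the circles defines a map from $B$ to the free loop space of the classifying space $B\overline{\Gamma}{}^{\infty}_1$ of cooriented Haefliger structures of codimension one. When $B$ is the universal base, this map is an isomorphism on integral homology. Morita \cite{Mo} used it to show that no power of the rational Euler class vanishes on $C^\infty$ flat circle bundles.

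The map is also defined in the real analytic category. Let $G=\Diff^\omega_+(S^1)$, let $\tG$ be its universal cover, both taken as discrete groups, and let $B\Gamma$ be the analytic Haefliger space. By a theorem of Haefliger, $B\Gamma$ is a $K(\pi,1)$. Its free loop space is therefore disconnected, and the Mather--Thurston map
$$
\mu: B\tG\longrightarrow L_T
$$
has values in one component, that of a closed transversal. The problem is whether $\mu$ is a homology equivalence, as it is in class $C^\infty$.

We show that it is not, in any positive degree, and we determine the homotopy type of $L_T$. Let $\sK$ be the set of conjugacy classes of non-trivial germs of increasing analytic diffeomorphisms of $(\R,0)$, and let $k_0$ be the class of $x\mapsto 2x$. The centralizer of a germ in the class $k$ is canonically a subgroup $R_k$ of $\R$, equal to $\R$ or to some $\frac1m\Z$. We regard $\R$ as the group of translations in $\tG$. Then $L_T$ is aspherical, with fundamental group
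$$
\big\langle\, \tG *_{\R}\tG,\ \ t_k\ (k\in\sK-\{k_0\})\ \big|\ t_k \text{ commutes with } R_k \,\big\rangle ,
$$
and $\mu$ is induced by the inclusion of the first factor (Theorem \ref{thm:centralizer}). It follows that for $n\geq 1$
$$
H_n(L_T)\cong H_n(\tG)\ \oplus\ H_n(\tG,\R)\ \oplus \bigoplus_{k\neq k_0}\Lambda^{n-1}_{\Z}R_k ,
$$
where the first summand is the image of $\mu_*$. The cokernel of $\mu_*$ thus has the rank of the continuum for every $n\geq1$. The same is true for the equivariant form of the map, whose source is $BG$ (Theorem \ref{thm:main}). Explicit analytic foliations of tori give cycles outside the image (Example \ref{ex:torus}). For the closed interval, by contrast, the corresponding map is a homotopy equivalence onto a component (Proposition \ref{prop:interval}).

The proof has two steps. We first recall that $\pi$ acts on a simply connected, non-Hausdorff analytic $1$-manifold $X$. We then study the class $T\in\pi$ of a closed transversal. It translates a line in $X$, and the stabilizer of this line in the centralizer of $T$ is $\tG$. But $T$ is also the class of every non-trivial germ at a fixed point, up to conjugacy. So it has many more invariant lines, which are joined to each other by fixed points. These lines and points form a tree, and we compute the action of the centralizer on it.

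\subsection{Earlier work}
The group $\pi$ and its basic properties are due to Haefliger \cite{H1}, \cite{H2}; see also Jekel \cite{J}. The arguments on simply connected $1$-manifolds in Section \ref{sec:leaf} are of a classical kind (Haefliger--Reeb \cite{HR}, Barbot \cite{Ba}), and we include proofs of what we use. Analytic flat circle bundles are compared with smooth ones by Nariman \cite{N} and by Kitano, Mitsumatsu and Morita \cite{KMM1}, \cite{KMM2}. We also recall that the last three authors have announced, in lectures, a homotopy left inverse of the analytic Mather--Thurston map, obtained by studying analytic germs at their fixed points. We have not seen a written account. The existence of a left inverse, which is part 1) of Theorem \ref{thm:main}, should be credited to them. Our contribution is the homotopy type of the target and the cokernel in all degrees.

Two related problems are not settled here: whether the powers of the rational Euler class are non-zero on $G$, and whether $H_2(\pi)=0$. We also make no claim about the variant of $\mu$ in which $B\Gamma$ is replaced by its plus construction before one takes loops.

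\section{Notations}\label{sec:not}

\begin{enumerate}
\item[1)] Analytic means real analytic. Groups are discrete, and homology has coefficients in $\Z$. Homotopy equivalence means weak homotopy equivalence.

\item[2)] $\tG$ is the group of increasing analytic diffeomorphisms of $\R$ which commute with $x\mapsto x+1$. It contains the translations $\R$, and $G=\tG/\Z$. By Herman \cite{He}, $G$ is perfect. Hence so is $\tG$, since $\Z$ lies in the perfect subgroup $\widetilde{PSL}_2(\R)$.

\item[3)] $\Gamma$ is the \'etale groupoid of germs of increasing analytic local diffeomorphisms of $\R$, and $G_0$ is its isotropy group at $0$. We denote by $\sK$ the set of conjugacy classes of $G_0-\{1\}$, and by $k_0$ the class of $x\mapsto 2x$.

\item[4)] $\pi=\pi_1(B\Gamma)$. As the space of objects of $\Gamma$ is contractible, a germ $g$ defines an element $[g]\in\pi$. The map $g\mapsto[g]$ is locally constant and satisfies $[gh]=[g][h]$. It is universal among maps from $\Gamma$ to groups with these two properties, and its image generates $\pi$. In particular, an increasing analytic embedding $f$ of an open interval into $\R$ has a well defined class $[f]$. We put
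$$
T=[x\mapsto x+1],\qquad Z=\{\gamma\in\pi:\ \gamma T=T\gamma\}.
$$

\item[5)] We use Haefliger's theorems (\cite{H1}, \cite{H2}, \cite{J}) that $B\Gamma$ is aspherical, and that a closed transversal of an analytic Haefliger structure is not null-homotopic. The second one says that $T\neq1$.

\item[6)] A compact, connected, Hausdorff analytic $1$-manifold without boundary is analytically isomorphic to $\R/\Z$. This is a special case of the uniqueness of analytic structures \cite{Gr}.

\item[7)] Let $k\in G_0-\{1\}$. If $k=\exp\xi$ for a germ $\xi$ of analytic vector field vanishing at $0$, then the centralizer of $k$ in $G_0$ is $\{\exp t\xi:\ t\in\R\}$. Otherwise the centralizer is infinite cyclic. For $k'(0)\neq1$ this is the linearization theorem of Koenigs. For $k'(0)=1$ it is the theorem of Baker, \'Ecalle and Liverpool \cite{Bk}, \cite{E}, \cite{L}.

We thus have an isomorphism $\tau$ from the centralizer onto a subgroup $R_k\subset\R$, with $\tau(k)=1$. In the first case $\tau(\exp t\xi)=t$ and $R_k=\R$. In the second case $R_k=\frac1m\Z$ for some $m\geq1$. The group $R_k$ depends only on the class of $k$ in $\sK$.

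\item[8)] $L_T$ is the component of the free loop space of $B\Gamma$ which corresponds to the conjugacy class of $T$. We write $L_T\hq S^1$ for its homotopy quotient by the rotation of loops.
\end{enumerate}

\section{The universal leaf space}\label{sec:leaf}

\subsection{Construction}

\begin{lem}\label{lem:conj}\ 
\begin{enumerate}
\item[1)] Let $g\in\Gamma$ be a germ at $x$ with $g(x)\neq x$. Then $[g]$ is conjugate to $T$.
\item[2)] If $k\in G_0-\{1\}$, then $[k]$ is conjugate to $T$.
\end{enumerate}
\end{lem}

\begin{proof}
1) Suppose first that $g(x)>x$. Gluing the ends of $[x,g(x)]$ by means of $g$ gives an oriented analytic circle. An oriented isomorphism of this circle with $\R/\Z$ lifts to an increasing analytic embedding $h$, defined on an open interval around $[x,g(x)]$, such that $h\circ g=h+1$ near $x$. Hence $[h][g][h]^{-1}=T$.

If $g(x)<x$, we apply this to $g^{-1}$ and find that $[g]$ is conjugate to $T^{-1}$. Now the germs of $x\mapsto2x$ at $1$ and at $-1$ have the same class in $\pi$. So $T^{-1}$ is conjugate to $T$.

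2) A representative of $k$ on an interval around $0$ moves some point, and 1) applies to its germ at that point.
\end{proof}

\begin{defn}
$X$ is the quotient of $\pi\times\R$ by the equivalence relation
$$
(\gamma[g],x)\sim(\gamma,g(x)),\qquad \gamma\in\pi,\quad g\in\Gamma\text{ a germ at }x.
$$
The group $\pi$ acts on $X$ on the left, and $\iota:\R\to X$ sends $x$ to the class of $(1,x)$.
\end{defn}

\begin{prop}\label{prop:X}\ 
\begin{enumerate}
\item[1)] The maps $\gamma\iota$, $\gamma\in\pi$, are open embeddings. They make $X$ a connected, oriented analytic $1$-manifold, not assumed Hausdorff, on which $\pi$ acts transitively. The map $k\mapsto[k]$ identifies $G_0$ with the stabilizer of $\iota(0)$.
\item[2)] Let $U\subset X$ be open, connected and non-empty. Every orientation preserving analytic local diffeomorphism $U\to X$ is the restriction of a unique element of $\pi$.
\item[3)] For $z\in X$, the space $X-\{z\}$ has exactly two components. One contains the points just to the left of $z$, the other the points just to the right of $z$.
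\end{enumerate}
\end{prop}

\begin{proof}
1) By definition, $\gamma\iota(x)=\iota(y)$ if and only if $\gamma=[g]$ for some germ $g$ from $x$ to $y$. Since $[g]$ is locally constant, one then has
\begin{equation}\tag{$*$}
\gamma\iota=\iota\circ g\quad\text{near }x.
\end{equation}
In particular the equivalence relation is open. If $\iota(x)=\iota(y)$, then $[g]=1$ for a germ $g$ from $x$ to $y$. By \ref{lem:conj} and $T\neq1$, this forces $x=y$. So the $\gamma\iota$ are open embeddings, and by $(*)$ the changes of chart lie in $\Gamma$.

The space $X$ is connected because the $[g]$ generate $\pi$ and $[g]\iota(\R)$ meets $\iota(\R)$. The action is transitive because $\Gamma$ is transitive on $\R$. The assertion on the stabilizer follows from $(*)$ and the injectivity of $\iota$.

2) If $\gamma$ is the identity near $\iota(x)$, then the germ $g$ in $(*)$ is the identity, so $\gamma=1$. By transitivity, an element of $\pi$ is determined by its germ at any one point of $X$.

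Let $f:U\to X$ be as in the statement. Near a point $z\in U$, in two charts $\gamma_1\iota$ and $\gamma_2\iota$, it is given by a germ $g\in\Gamma$. Therefore it agrees near $z$ with $\gamma_2[g]\gamma_1^{-1}$. By uniqueness this element is a locally constant function of $z$, hence constant.

3) We first show that every covering $X'\to X$ has a section. Let $\Omega$ be the set of pairs $(\gamma,\omega)$, where $\gamma\in\pi$ and $\omega:\R\to X'$ lifts $\gamma\iota$. If $g$ is a germ at $x$, then $\omega\circ g$ extends uniquely to a lift $\omega\cdot g$ of $\gamma[g]\iota$. This gives a permutation of $\Omega$ which is locally constant in $g$ and compatible with composition. By \ref{sec:not}, 4), we obtain a right action of $\pi$ on $\Omega$, covering right multiplication on $\pi$. If $\omega$ is a lift of $\iota$, then $\gamma\iota(x)\mapsto(\omega\cdot\gamma)(x)$ is a well defined continuous section.

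Now let $I$ be a chart around $z$. Points of $X$ are closed and $X$ is connected, so every component of $X-\{z\}$ contains one of the two halves of $I-\{z\}$. Glue the trivial double covers of $I$ and of $X-\{z\}$, by the identity over one half and by the exchange of sheets over the other. If $X-\{z\}$ were connected, the resulting double cover of $X$ would have no section.
\end{proof}

\subsection{Intervals}

An {\it interval} of $X$ is an open subset homeomorphic to $\R$. It is ordered by the orientation. We say that $z$ {\it separates} two points, or two connected sets, if they lie in different components of $X-\{z\}$.

\begin{lem}\label{lem:intervals}\ 
\begin{enumerate}
\item[1)] The intersection of two intervals is empty or an interval.
\item[2)] An orientation preserving local homeomorphism $\R\to X$ is injective.
\item[3)] Let $Y\subset X$ be an open set which contains two points $a,b$ and all the points separating them. Then $a$ and $b$ lie in the same component of $Y$.
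\end{enumerate}
\end{lem}

\begin{proof}
1) Let $x,y\in I\cap I'$. By \ref{prop:X}, 3), a point of $I$ between $x$ and $y$ separates them. So it belongs to the connected set $I'$.

2) The preimage of a point $z$ is closed and discrete. Between two consecutive passages through $z$, the path would join the right side of $z$ to its left side inside $X-\{z\}$. This is impossible.

3) Choose intervals $I_1,\dots,I_n$ with $a\in I_1$, $b\in I_n$ and $J_j=I_j\cap I_{j+1}\neq\emptyset$ for $1\leq j<n$, where $n$ is minimal. If $n=1$, the segment of $I_1$ from $a$ to $b$ lies in $Y$. Assume $n\geq2$, and put $J_0=\{a\}$, $J_n=\{b\}$. By minimality, $I_j\cap I_l=\emptyset$ for $|j-l|\geq2$, the point $a$ lies only in $I_1$, and $b$ lies only in $I_n$.

Thus $J_{j-1}$ and $J_j$ are disjoint connected subsets of $I_j$. Let $K_j$ consist of the points of $I_j$ between them, together with $a$ if $j=1$ and with $b$ if $j=n$. It is a non-empty compact segment, possibly a point. A point of $K_j-\{a,b\}$ belongs to no $I_l$ with $l\neq j$, and has $J_{j-1}$ and $J_j$ on opposite sides. So it separates $a$ from $b$. Hence $K_j\subset Y$.

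It remains to join $K_j$ to $K_{j+1}$ in $Y$. Let $p\in K_j$ and $p'\in K_{j+1}$ be the endpoints adjacent to $J_j$. Each of them is a limit of one of the two ends of the interval $J_j$. If it is the same end for both, then connected neighbourhoods of $p$ and $p'$ in $Y$ meet. If not, every $z\in J_j$ separates $K_j$ from $K_{j+1}$. Such a $z$ lies only in $I_j$ and $I_{j+1}$, so $a$ is joined to $K_j$, and $b$ to $K_{j+1}$, inside $X-\{z\}$. Therefore $z$ separates $a$ from $b$. So $J_j\subset Y$, and $\{p\}\cup J_j\cup\{p'\}$ is a connected subset of $Y$.
\end{proof}

We write $x<y$ if some interval contains $x$ and $y$ in this order. By \ref{lem:intervals}, 1), neither the order nor the segment $[x,y]$ depends on the interval.

\section{The centralizer of a closed transversal}

\subsection{Invariant lines}

\begin{defn}
A {\it line} is a $T$-invariant interval $A\subset X$ on which $T$ has no fixed point. It is {\it positive} if $x<Tx$ for $x\in A$, and {\it negative} otherwise. A {\it coordinate} on $A$ is an analytic diffeomorphism $u:A\to\R$ with $u\circ T=u+1$.
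\end{defn}

For example, $\iota(\R)$ is a positive line with coordinate $\iota^{-1}$. Coordinates are increasing on positive lines and decreasing on negative ones.

\begin{prop}\label{prop:lines}\ 
\begin{enumerate}
\item[1)] Distinct lines are disjoint. Their union is the set of $x$ such that $x<Tx$ or $Tx<x$.
\item[2)] There are lines of both signs, and every line has a coordinate.
\item[3)] For each sign, $Z$ acts simply transitively on the pairs $(A,u)$ consisting of a line of that sign and a coordinate on it. In particular, $u$ identifies the stabilizer of $A$ in $Z$ with $\tG$, and $T$ corresponds to the translation by $1$.
\end{enumerate}
\end{prop}

\begin{proof}
1) A line through $x$ is the union of the translates, under the powers of $T$, of the segment joining $x$ and $Tx$. So it is determined by $x$. Conversely, suppose $x<Tx$. The segments $T^n[x,Tx]$, put end to end, define an orientation preserving local homeomorphism $\R\to X$. By \ref{lem:intervals}, 2), its image is a line. The case $Tx<x$ is the same.

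2) By \ref{lem:conj} there is a $w\in\pi$ with $wT^{-1}w^{-1}=T$. Then $w\iota(\R)$ is a negative line. For any line $A$, the quotient $A/\langle T\rangle$ is an analytic circle. An isomorphism of it with $\R/\Z$ lifts, up to sign, to a coordinate.

3) Elements of $Z$ preserve the orientation and commute with $T$. So they permute the pairs of a given sign. If $(A,u)$ and $(A',u')$ have the same sign, then $u'^{-1}\circ u$ preserves the orientation. By \ref{prop:X}, 2), it is the restriction of a unique $\gamma\in\pi$. The elements $\gamma T$ and $T\gamma$ agree on $A$, so they are equal.
\end{proof}

\subsection{Fixed points}

Let $F\subset X$ be the fixed set of $T$. Write a point $p\in F$ as $\gamma\iota(0)$. Then $\gamma^{-1}T\gamma=[k]$ with $k\in G_0-\{1\}$. The class of $k$ in $\sK$ does not depend on $\gamma$. We call it the {\it type} of $p$.

\begin{prop}\label{prop:fixed}\ 
\begin{enumerate}
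\item[1)] The type defines a bijection from the set of $Z$-orbits in $F$ onto $\sK$. If $p$ has type $k$, its stabilizer $Z_p$ is identified with the centralizer of $k$ in $G_0$. So one has an isomorphism $\tau:Z_p\to R_k$ with $\tau(T)=1$.
\item[2)] The points just to the left of $p\in F$ form a half-line in a line $A_\ell(p)$. The points just to the right of $p$ form a half-line in a line $A_r(p)$.
\item[3)] Each of these two lines has a coordinate $u$ such that
$$
u\circ c=u+\tau(c)\qquad\text{for all }c\in Z_p.
$$
We call such a coordinate {\rm adapted to $p$}.
\end{enumerate}
\end{prop}

\begin{proof}
1) Every type occurs, by \ref{lem:conj}, 2), and the type is constant on $Z$-orbits. Suppose $p=\gamma\iota(0)$ and $p'=\gamma'\iota(0)$ have the same type. After multiplying $\gamma'$ on the right by an element of $G_0$, we have $\gamma^{-1}T\gamma=\gamma'^{-1}T\gamma'$. Then $\gamma'\gamma^{-1}$ lies in $Z$ and sends $p$ to $p'$. Finally $\gamma^{-1}Z_p\gamma$ is the centralizer of $[k]$ in the stabilizer $G_0$ of $\iota(0)$.

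2) As $k$ is analytic and different from the identity, $p$ is an isolated fixed point. By \ref{prop:lines}, 1), a small one-sided punctured neighbourhood of $p$ is covered by lines. It is connected, so it lies in a single line. One of $T^{\pm1}$ moves its points towards $p$, and their iterates converge to $p$. So it is a half-line of that line.

3) Let $A$ be one of the two lines. It is preserved by $Z_p$. Suppose $R_k=\frac1m\Z$, and let $c\in Z_p$ satisfy $\tau(c)=\frac1m$. Since $c^m=T$, the element $c$ has no fixed point on $A$, and $A/\langle c\rangle$ is an analytic circle. An isomorphism of it with $\R/\frac1m\Z$ lifts, up to sign, to the required coordinate.

Suppose now that $R_k=\R$. Near $p$, an element $c\in Z_p$ is the time $\tau(c)$ map of an analytic vector field $\xi$ with an isolated zero at $p$. On a small half-line of $A$ adjacent to $p$, choose $u$ with $du(\xi)=1$. For each $c$ one has $u\circ c=u+\tau(c)$ close enough to $p$. Using this equation for $c=T$, we extend $u$ to an analytic local diffeomorphism $A\to\R$ with $u\circ T=u+1$. This is a coordinate. The equations for the other $c$ then hold on all of $A$ by analytic continuation.
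\end{proof}

\subsection{The tree}

\begin{defn}
$\sT$ is the oriented graph whose vertices are the lines and whose edges are the points of $F$. The edge $p$ goes from $A_\ell(p)$ to $A_r(p)$.
\end{defn}

\begin{prop}\label{prop:tree}
The graph $\sT$ is a tree.
\end{prop}

\begin{proof}
The lines and fixed points along a path of $\sT$ which avoids the edge $p$ form a connected subset of $X-\{p\}$. Since $p$ separates $A_\ell(p)$ from $A_r(p)$, no such path joins the two ends of $p$. So $\sT$ has no circuit.

Let $Y$ be the union of $F$ and of all the lines. By \ref{prop:fixed}, 2), the lines and fixed points of one component of $\sT$ form an open subset of $X$. These open sets partition $Y$. So it is enough to show that any two distinct lines $A$ and $B$ lie in the same component of $Y$. By \ref{lem:intervals}, 3), this follows once we know that every $z\notin A\cup B$ which separates $A$ from $B$ belongs to $Y$.

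We may assume that $Tz\neq z$. Let $U\supset A$ and $V\supset B$ be the components of $X-\{z\}$. After exchanging $A$ and $B$ if necessary, we have $Tz\in V$. The set $U\cup\{z\}$ is connected, contains $A$, and avoids $Tz$. The component of $X-\{Tz\}$ which contains $A=TA$ is $TU$. Therefore
$$
U\cup\{z\}\subset TU.
$$
It follows that $T^nU\cup\{T^nz\}\subset T^mU$ for $n<m$. Since $T^mz\notin T^mU$, the points $T^nz$ are pairwise distinct, and $T^{n+1}z$ separates $T^nz$ from $T^mz$ whenever $m\geq n+2$.

Join $A$ to $B$ by a finite chain of intervals. Every $T^nz$ separates $A$ from $B$, so it lies in one of these intervals. Hence some interval $I$ contains two points $T^nz$ and $T^mz$ with $n<m$. It then contains $T^{n+1}z$, which either equals $T^mz$ or separates the two points. So $z$ and $Tz$ lie in the interval $T^{-n}I$. By \ref{prop:lines}, 1), $z$ lies on a line.
\end{proof}

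\begin{thm}\label{thm:centralizer}
There is an isomorphism
$$
Z\cong\big\langle\,\tG*_{\R}\tG,\ \ t_k\ (k\in\sK-\{k_0\})\ \big|\ t_k\,a\,t_k^{-1}=a\ \text{ for }a\in R_k\,\big\rangle .
$$
Here the two copies of $\tG$ are amalgamated by the identity of the translation group $\R$. The homomorphism $\tG\to Z$, $f\mapsto[f]$, is the inclusion of the first copy, and $T$ is the element $1\in\R$.
\end{thm}

\begin{proof}
The group $Z$ acts on the tree $\sT$ and preserves the orientation of the edges. By \ref{prop:lines} and \ref{prop:fixed}, the quotient graph has two vertices, one for each sign, and its set of edges is $\sK$.

Let $p_0$ be a fixed point of type $k_0$. Then $A_+=A_r(p_0)$ is positive and $A_-=A_\ell(p_0)$ is negative. So the edge $k_0$ is a maximal tree of the quotient graph. Choose coordinates $u_\pm$ on $A_\pm$ adapted to $p_0$. Moving $p_0$ by an element of $Z$, we may assume that $(A_+,u_+)=(\iota(\R),\iota^{-1})$. These coordinates identify both vertex stabilizers with $\tG$. In each of them, an element $c\in Z_{p_0}$ is the translation by $\tau(c)$. We identify $Z_{p_0}$ with $\R$ accordingly.

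For $k\neq k_0$, choose a fixed point $p$ of type $k$, and adapted coordinates on $A_\ell(p)$ and $A_r(p)$. By \ref{prop:lines}, 3), there are elements $\gamma_\ell,\gamma_r\in Z$ which carry these two lines, with their coordinates, to the pairs $(A_\pm,u_\pm)$ of the respective signs. For $c\in Z_p$, both $\gamma_\ell c\gamma_\ell^{-1}$ and $\gamma_rc\gamma_r^{-1}$ are then the translation by $\tau(c)$.

Thus, in the quotient graph of groups, both vertex groups are $\tG$, the group of the edge $k$ is $R_k$, and its two maps to vertex groups are the inclusions $R_k\subset\R\subset\tG$. A group acting on a tree without inversion is the fundamental group of the quotient graph of groups (\cite{S}, I.5.4, Theorem 13). This gives the presentation, with $t_k=\gamma_r\gamma_\ell^{-1}$.
\end{proof}

\section{The Mather--Thurston map}

\subsection{The circle}

Analytic foliated $S^1$-products are classified by $B\tG$. The total space of the universal one is the homotopy quotient of $\R$ by $\tG\times\Z$, where $\Z$ acts by translations. Its $\Gamma$-structure is a map $B\tG\times S^1\to B\Gamma$, which induces $(f,n)\mapsto[f]T^n$ on fundamental groups. The adjoint is the Mather--Thurston map
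$$
\mu:B\tG\to L_T.
$$
In the same way, the $\Gamma$-structure on the total space of the universal flat circle bundle defines the equivariant map
$$
\bar\mu:BG\to L_T\hq S^1.
$$

Since $B\Gamma$ is aspherical, $L_T$ is a $K(Z,1)$, and $\mu$ induces $f\mapsto[f]$. The $S^1$-orbit of the base loop represents $T\in Z$, which has infinite order. So $L_T\hq S^1$ is a $K(Z/\langle T\rangle,1)$, and $\bar\mu$ induces the quotient homomorphism $G\to Z/\langle T\rangle$.

\begin{thm}\label{thm:main}\ 
\begin{enumerate}
\item[1)] The maps $\mu$ and $\bar\mu$ have left inverses in the homotopy category.
\item[2)] For $n\geq1$ there are isomorphisms
\begin{align*}
H_n(L_T)&\cong H_n(\tG)\oplus H_n(\tG,\R)\oplus\bigoplus_{k\neq k_0}\Lambda^{n-1}_{\Z}R_k,\\
H_n(L_T\hq S^1)&\cong H_n(G)\oplus H_n(G,\R/\Z)\oplus\bigoplus_{k\neq k_0}H_{n-1}(R_k/\Z),
\end{align*}
under which $\mu_*$ and $\bar\mu_*$ are the inclusions of the first summands.
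\item[3)] For every $n\geq1$, the cokernels of $\mu_*$ and $\bar\mu_*$ in degree $n$ have rank $2^{\aleph_0}$. In particular the Mather--Thurston theorem fails for analytic diffeomorphisms of the circle, in every positive degree and already with rational coefficients.
\item[4)] $H_1(\tG)=0$, whereas $H_1(L_T)$ is the free abelian group on $\sK-\{k_0\}$.
\end{enumerate}
\end{thm}

\begin{proof}
1) Define $\rho:Z\to\tG$ to be the identity on both copies of $\tG$ and to send every $t_k$ to the identity element. This respects the relations of \ref{thm:centralizer}. It is a left inverse of $f\mapsto[f]$, and it descends to a left inverse $\bar\rho:Z/\langle T\rangle\to G$.

2) We use functorial classifying spaces, so that $BR_k\subset B\R\subset B\tG$. The graph of spaces associated with \ref{thm:centralizer} is aspherical, because the edge groups inject into the vertex groups. It is homotopy equivalent to
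$$
W=\big(B\tG\cup_{B\R}B\tG\big)\ \cup\ \bigcup_{k\neq k_0}\big(BR_k\times S^1\big),
$$
where $BR_k\times S^1$ is attached along $BR_k\times\{*\}\subset B\R$. Collapsing the first copy of $B\tG$ gives
$$
W/B\tG=\big(B\tG/B\R\big)\ \vee\ \bigvee_{k\neq k_0}\big((BR_k)_+\wedge S^1\big).
$$
Therefore
$$
H_n(W,B\tG)=H_n(\tG,\R)\oplus\bigoplus_{k\neq k_0}H_{n-1}(R_k).
$$
By 1), the long exact sequence of the pair splits. As $R_k$ is torsion free and abelian, $H_{n-1}(R_k)=\Lambda^{n-1}_{\Z}R_k$. This proves the first formula.

The element $T$ acts trivially on $\sT$. So $Z/\langle T\rangle$ acts on $\sT$ with the same quotient graph, with vertex groups $G$ and with edge groups $R_k/\Z$. The same argument gives the second formula.

3) The germs $x\mapsto\lambda x$, for $\lambda>0$ and $\lambda\neq1,2$, give $2^{\aleph_0}$ distinct classes $k\neq k_0$ with $R_k=\R$. After tensoring with $\Q$, each of them contributes $\Lambda^{n-1}_{\Q}\R$ to the first cokernel and $\Lambda^{n-1}_{\Q}(\R/\Q)$ to the second. Both spaces are non-zero. So the ranks are at least $2^{\aleph_0}$. They are not larger, since $\Gamma$, and hence $\pi$, has at most $2^{\aleph_0}$ elements.

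4) The group $\tG$ is perfect, so $H_1(\tG)=H_1(\tG,\R)=0$. Now apply 2).
\end{proof}

\begin{ex}\label{ex:torus}
Let $n\geq1$, and let $a_1,\dots,a_{n-1}\in\R$ be linearly independent over $\Q$. On the torus $\R^{n+1}/\Z^{n+1}$, with coordinates $(x,s_1,\dots,s_{n-1},y)$, consider the analytic foliation
$$
dy+\sin(2\pi y)\,\big(dx+a_1ds_1+\dots+a_{n-1}ds_{n-1}\big)=0.
$$
The circles in the $x$-direction form a family of loops in $B\Gamma$, parametrized by an $n$-torus. This family is an $n$-cycle of $L_T$, no non-zero multiple of which is homologous to a cycle coming from $B\tG$.

To see this, let $\varphi^t$ be the flow of $\sin(2\pi y)\,\partial_y$ on $\R$. On the universal cover, the foliation has the first integral $\varphi^{x+\sum a_is_i}(y)$. So the coordinate circles are sent to $[\varphi^1]$, to the $[\varphi^{a_i}]$, and to $[y\mapsto y+1]$. By \ref{lem:conj}, $[\varphi^1]$ is conjugate to $T$. We may therefore use it in place of $T$ to define $Z$ and $\sT$.

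In this tree, $\iota(\R)$ defines a path, infinite in both directions, whose edges are the points of $\frac12\Z$. Their types alternate between the classes of $x\mapsto e^{2\pi}x$ and $x\mapsto e^{-2\pi}x$. The $[\varphi^{a_i}]$ fix the path, and $[y\mapsto y+1]$ shifts it by two edges. Consider the Mayer--Vietoris boundary map of the action on the tree,
$$
H_n(Z)\to\bigoplus_{k\in\sK}H_{n-1}(R_k).
$$
It vanishes on the homology of the vertex groups. By naturality, it sends our cycle to $\pm\,a_1\wedge\dots\wedge a_{n-1}$ in each of the two summands concerned. This element has infinite order; for $n=1$ it is $\pm1\in\Z$.
\end{ex}

\subsection{Comparison with the smooth case}

In class $C^\infty$ the free loop space is connected. The constant loops then show that all powers of the Euler class are non-zero on its homotopy quotient, and Thurston's theorem carries this over to flat circle bundles. In the analytic case $L_T$ contains no constant loop. Although $L_T\hq S^1$ has much more homology than $BG$, the additional cycles do not detect further powers of the Euler class.

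\begin{cor}
Let $e\in H^2(L_T\hq S^1;\Q)$ be the Euler class of the circle action, and let $n\geq1$. Then $e^n\neq0$ if and only if the $n$-th power of the Euler class is non-zero in $H^{2n}(G;\Q)$.
\end{cor}

\begin{proof}
The two Euler classes are the classes of the central extensions $Z\to Z/\langle T\rangle$ and $\tG\to G$. The inclusion $\tG\to Z$ and the retraction $\rho$ both restrict to the identity on the central subgroup $\Z$. So each class is a pull-back of the other.
\end{proof}

\subsection{Comparison with the interval}

Let $G_{[0,1]}$ be the group of increasing diffeomorphisms of $[0,1]$ which are analytic up to the boundary, and let $G_1$ be the isotropy group of $\Gamma$ at $1$. A flat bundle with fibre $[0,1]$ has holonomy germs along its two boundary leaves. So the natural target of the Mather--Thurston map is now the space $P$ of paths in $B\Gamma$ from $BG_0$ to $BG_1$, that is, the homotopy fibre product of $BG_0\to B\Gamma\leftarrow BG_1$.

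\begin{prop}\label{prop:interval}
The map $BG_{[0,1]}\to P$ is a homotopy equivalence onto a component.
\end{prop}

\begin{proof}
By \ref{prop:X}, 1), the groups $G_0$ and $G_1$ inject into $\pi$ as the stabilizers of $\iota(0)$ and $\iota(1)$. The germs of $f\in G_{[0,1]}$ at $0$ and at $1$ have the same class in $\pi$. So the map has values in the component of the trivial double coset, which is a $K(G_0\cap G_1,1)$, and it induces $f\mapsto[f]$. An element of $G_0\cap G_1$ preserves the segment $[\iota(0),\iota(1)]$, hence restricts to an element $f$ of $G_{[0,1]}$. By \ref{prop:X}, 2), it equals $[f]$. Thus $G_{[0,1]}\to G_0\cap G_1$ is an isomorphism.
\end{proof}

\end{document}
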